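\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\numberwithin{equation}{section}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\rot}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\Cinf}{{\mathscr C}^\infty}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lip}{\mathscr L}
\newcommand{\Haus}{\mathcal H}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\cdiv}{c_{\mathrm{div}}}
\newcommand{\cP}{c_{\mathrm{P}}}
\newcommand{\ciso}{c_{\mathrm{iso}}}
\let\ov\overline

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

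\title[The divergence equation on arbitrary domains]{Potentials, capacity, and the divergence equation on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega$ be an open subset of $\R^n$ with finite measure and let $1<p<\infty$. We determine exactly when every $f$ in $L^p(\Omega)$ with mean zero has a potential $u$ in $W^{1,p}_0(\Omega,\R^n)$, meaning that $\Div u=f$. The condition is an isoperimetric inequality in which surface area is weighted by the capacitary distance to the complement of $\Omega$. Nothing is assumed about the boundary. The criterion is deduced from a description of the range of the divergence which holds on every open set, with constants independent of the set. It follows that solvability for one exponent implies solvability for all smaller exponents, that solvability is a bi-Lipschitz invariant, and that the inf-sup constant of the Stokes problem is determined, up to dimensional factors, by the spectral gap of a scalar operator.
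\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Much of the theory of incompressible flow rests on the following question. Let $\Omega$ be a bounded domain in $\R^n$ and let $1<p<\infty$. Given $f$ in $L^p(\Omega)$ with $\int f=0$, can one solve
\begin{equation}\label{eq:div}
\Div u=f,\qquad u\in W^{1,p}_0(\Omega,\R^n)\ ?
\end{equation}
If the answer is yes for all such $f$, we say that \eqref{eq:div} is \emph{solvable} on $\Omega$. For $p=2$ this is the inf-sup condition of Ladyzhenskaya, Babu\v{s}ka and Brezzi, which is what places the pressure of a Stokes flow in $L^2(\Omega)$.

On Lipschitz domains, solvability goes back to J.~Ne\v{c}as \cite{Ne}, and M.~E.~Bogovski\u{\i} \cite{Bo} produced a solution by means of an integral operator. Such potential maps are now well understood for forms of every degree. M.~Costabel and A.~McIntosh \cite{CM} showed that they are pseudodifferential operators, and Costabel, McIntosh and R.~Taggart \cite{CMT} constructed them on special Lipschitz domains as convolutions with kernels supported in a cone. G.~Acosta, R.~Dur\'an and M.~Muschietti \cite{ADM} used twisted cones to treat all John domains; see also \cite{DRS}. Since \eqref{eq:div} is not solvable on a domain with an outward cusp, one is led to ask for a characterisation of the domains on which it is solvable. The monograph \cite{AD} gives an account of this problem.

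The closest results that we know of are those of Dur\'an \cite{Du} and of R.~Jiang, A.~Kauranen and P.~Koskela \cite{JKK}, following earlier work in \cite{DMRT}. Write $d(x)=\dist(x,\partial\Omega)$. These authors show that a Poincar\'e inequality with weight $d$ is equivalent to solving \eqref{eq:div} with the extra requirement that $u/d\in L^p$. This settles the problem on domains which satisfy Hardy's inequality, and so on all domains if $p>n$. It is also proved in \cite{JKK} that the John condition is necessary under a separation hypothesis. When $p\leq n$, which always includes the case $p=2$, the condition with weight $d$ is not necessary, and to our knowledge no characterisation has been available.

In this paper we solve the problem for all domains and all exponents. The weight $d$ has to be replaced by the \emph{capacitary distance} $\delta(x)$, the least radius at which the complement of $\Omega$ occupies a fixed small proportion, in the sense of $p$-capacity, of the ball centred at $x$ (see Definition~\ref{def:delta}). The following is part of Theorem~\ref{th:iso}.

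\begin{theorem}\label{th:intro}
Suppose that $n\geq2$, $1<p<\infty$ and $\Omega$ is an open subset of $\R^n$ with finite measure. Then \eqref{eq:div} is solvable on $\Omega$ if and only if there is a constant $c$ such that
\begin{equation}\label{eq:iso}
|E|\leq c\int_{\Omega\cap\partial E}\delta\,d\Haus^{n-1}
\end{equation}
for every open subset $E$ of $\Omega$ with $|E|\leq\frac12|\Omega|$.
\end{theorem}

Behind this lies an estimate which holds on every open set, whether or not \eqref{eq:div} is solvable there. We prove in Theorem~\ref{th:main} that
\[
\sup_{u\in\Cinf_0(\Omega,\R^n)}\frac{\int q\Div u}{\norm{\nabla u}_p}
\ \approx\ \inf_h\big(\norm{q-h}_{p'}+\norm{\delta\nabla h}_{p'}\big),
\]
with constants that do not depend on $\Omega$. This identifies the range of the divergence even when it is not closed. The right-hand side is a scalar quantity which behaves well under truncation and under changes of variable. From this we deduce that solvability passes from one exponent to every smaller one, and that it is preserved by bi-Lipschitz maps, although the Piola transform of such a map does not preserve $W^{1,p}$.

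The difficulty is that, within distance $\delta(x)$ of $x$, the complement may be a nearly dense dust of positive capacity, which leaves no room for cones. One can multiply a vector field by a capacitary cut-off, but the resulting error in the divergence, summed over all scales, need not be small. Our main idea is to cut off each component $u_i$ by its own function $\chi_i$, elongated in the $i$th direction. Only $\partial_i\chi_i$ enters the divergence, and this derivative can be made small because compressing a set does not essentially increase its capacity. The other ingredients are adapted from known ones. We use medians and stopping times as in A.~Lerner's oscillation formula \cite{Le}, and Wolff potentials as in the work of L.~Hedberg and T.~Wolff \cite{HW} on spectral synthesis. Capacitary radii were used by V.~Maz'ya and M.~Shubin \cite{MS} in spectral theory. A Hardy inequality with the weight $\delta$ was proposed for $p=2$ by Maz'ya \cite{Ma18}. We claim no priority for that inequality, but include a short proof modelled on an argument of A.~Wannebo \cite{Wa}.

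Section~\ref{s:notation} fixes notation and lists the facts about capacity which we quote. Section~\ref{s:range} opens with the main estimate and the description of the range, and continues with their proof. The isoperimetric criterion is derived in Section~\ref{s:iso}. In Section~\ref{s:consequences} we study the dependence on the exponent and on the domain, and show by an example that the main estimate does not carry over to the curl.

\section{Notation and definitions}\label{s:notation}

Throughout, $n\geq2$, $1<p<\infty$, $p'=p/(p-1)$, $\Omega$ is a nonempty open subset of $\R^n$, and $F=\R^n\setminus\Omega$. Functions are real valued, and those defined on $\Omega$ are extended by zero. We write $B_r(x)$ for the open ball with centre $x$ and radius $r$, and $M$ for the centred Hardy--Littlewood maximal operator. The projection $\R^n\to\R^{n-1}$ which omits the $i$th coordinate is $\pi_i$, and $|\pi_iS|$ is the outer measure of $\pi_iS$ in $\R^{n-1}$.

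Let $\dot W^{1,p}_0(\Omega,\R^n)$ be the completion of $\Cinf_0(\Omega,\R^n)$ in the norm $\norm{\nabla u}_p$. It is reflexive, and equals $W^{1,p}_0(\Omega,\R^n)$ if $|\Omega|<\infty$. For $q$ locally integrable in $\Omega$, set
\[
\norm{\nabla q}_*=\sup\Big\{\int q\Div u:\ u\in\Cinf_0(\Omega,\R^n),\ \norm{\nabla u}_p\leq1\Big\}.
\]

If $r>0$ and $S\subset\R^n$, the capacity of $S$ at scale $r$ is
\[
\Capa_r(S)=\inf\int_{\R^n}\big(|\nabla g|^p+r^{-p}|g|^p\big),
\]
where $g$ ranges over the functions in $W^{1,p}(\R^n)$ with $g\geq1$ almost everywhere in a neighbourhood of $S$. It is subadditive. When $S$ is compact, one may restrict to Lipschitz functions with $0\leq g\leq1$.

\begin{definition}\label{def:delta}
The \emph{capacity density} of $F$ is
\[
\kappa(x,r)=r^{p-n}\Capa_r\big(F\cap\ov{B_r(x)}\big).
\]
Given $\eps$ in $(0,1]$, the \emph{capacitary distance} from a point $x$ of $\Omega$ to $F$ is
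\[
\delta(x)=\delta_{p,\eps}(x)=\inf\{r>0:\kappa(x,r)\geq\eps\}.
\]
\end{definition}

The function $\kappa$ is upper semicontinuous and bounded in terms of $n$ and $p$. Thus $\delta$ is lower semicontinuous, and the infimum is attained when it is finite. We have $\dist(x,F)\leq\delta(x)\leq\infty$, and we agree that $\infty\cdot0=0$. Directly from the definition,
\begin{equation}\label{eq:mono}
\kappa(x,r)\leq(R/r)^n\kappa(y,R)\qquad\text{whenever }B_r(x)\subset B_R(y).
\end{equation}
If $p>n$ then points have positive capacity, so $\delta=\dist(\cdot,F)$ for small $\eps$.

We quote three classical facts. Each reduces by scaling to the case $r=1$, in which $\Capa_1$ is comparable to the Bessel capacity $C_{1,p}$. The constant $c_0$ depends only on $n$ and $p$.

\begin{enumerate}
\item[(C1)] (\cite[Chapter 14]{Ma}) If $v$ is Lipschitz and vanishes on $F\cap\ov{B_r(x)}$, then
\[
\kappa(x,r)\int_{B_r(x)}|v|^p\leq c_0r^p\int_{B_r(x)}|\nabla v|^p.
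\]
\item[(C2)] (\cite[Theorem 5.2.1]{AH}) If $p\leq n$ and $T$ is a linear map of $\R^n$ with norm at most $1$, then $\Capa_r(TS)\leq c_0\Capa_r(S)$.
\item[(C3)] (\cite[Proposition 6.3.12]{AH}) If $p\leq n$ and $\nu$ is a finite positive measure, then the Wolff potential
\[
W^\nu_r(x)=\int_0^r\big(t^{p-n}\nu(B_t(x))\big)^{p'-1}\,\frac{dt}t
\]
satisfies $\Capa_r(\{W_r^\nu>s\})\leq c_0s^{1-p}\nu(\R^n)$ for all $s>0$.
\end{enumerate}

Dyadic cubes are half-open, and those of generation $j$ have side $2^{-j}$. A cube $Q$ has centre $x_Q$ and side $\ell(Q)$, and $3Q$ is the union of $Q$ and its neighbours of the same size. Put $L=4n$ and
\[
B_Q=\ov{B_{L\ell(Q)}(x_Q)},\qquad\kappa(Q)=\kappa(x_Q,L\ell(Q)).
\]
A family $\mathcal S$ of dyadic cubes is \emph{$\Lambda$-Carleson} if $\sum_{Q\in\mathcal S,\,Q\subset P}|Q|\leq\Lambda|P|$ for every dyadic cube $P$. For such a family and $1<t<\infty$, the Carleson embedding theorem and its dual state that
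\begin{equation}\label{eq:carleson}
\sum_{Q\in\mathcal S}\Big(\frac1{|Q|}\int_Q|g|\Big)^t|Q|\leq c\norm g_t^t,\qquad
\Big\Vert\sum_{Q\in\mathcal S}b_Q\ind_Q\Big\Vert_t^t\leq c\sum_{Q\in\mathcal S}|b_Q|^t|Q|,
\end{equation}
where $c$ depends only on $t$ and $\Lambda$.

Numbered constants $c_0,c_1,\dots$ depend only on $n$ and $p$. The letter $C$ denotes constants depending only on $n$, $p$ and $\eps$.

\section{The range of the divergence on an open set}\label{s:range}

Let $\Lip$ be the space of functions in $L^{p'}(\Omega)$ which are locally Lipschitz in $\Omega$. Their gradients are always taken in $\Omega$. For $q$ in $L^{p'}(\Omega)$, define
\[
K(q)=\inf_{h\in\Lip}\big(\norm{q-h}_{p'}+\norm{\delta\nabla h}_{p'}\big).
\]

\begin{theorem}\label{th:main}
There is a positive number $\eps_0$, depending only on $n$ and $p$, with the following property. If $0<\eps\leq\eps_0$, then for every open set $\Omega$,
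\[
C^{-1}K(q)\leq\norm{\nabla q}_*\leq CK(q)\qquad\forall q\in L^{p'}(\Omega).
\]
\end{theorem}

We first record what this says about potentials. For $f$ in $L^p(\Omega)$, let
\[
[f]=\sup\Big\{\int fh:\ h\in\Lip,\ \norm{\delta\nabla h}_{p'}\leq1\Big\}.
\]

\begin{corollary}\label{cor:range}
Suppose that $0<\eps\leq\eps_0$ and $f\in L^p(\Omega)$. There exists $u$ in $\dot W^{1,p}_0(\Omega,\R^n)$ with $\Div u=f$ if and only if $[f]<\infty$. In that case
\[
C^{-1}\big(\norm f_p+[f]\big)\leq\inf_{\Div u=f}\norm{\nabla u}_p\leq C\big(\norm f_p+[f]\big).
\]
\end{corollary}

\begin{proof}
If $\Div u=f$ then $\norm f_p\leq\sqrt n\norm{\nabla u}_p$, and $\int fh\leq C\norm{\nabla u}_p\norm{\delta\nabla h}_{p'}$ because $K(h)\leq\norm{\delta\nabla h}_{p'}$. Conversely, if $[f]<\infty$ then
\[
\Big|\int fq\Big|\leq\big(\norm f_p+[f]\big)K(q)\leq C\big(\norm f_p+[f]\big)\norm{\nabla q}_*\qquad\forall q\in L^{p'}(\Omega).
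\]
Since $\norm{\nabla q}_*$ is the norm of the image of $q$ under the adjoint of $\Div$, the Hahn--Banach theorem and reflexivity give a solution with the required bound.
\end{proof}

In particular, suppose that $f=\Div j$ with no flux through the boundary, in the sense that $\int fh=-\int j\cdot\nabla h$ for the functions $h$ above. Then $j$, however rough, can be replaced by a potential $u$ with
\begin{equation}\label{eq:upgrade}
\norm{\nabla u}_p\leq C\big(\norm{\Div j}_p+\norm{j/\delta}_p\big).
\end{equation}

\begin{remark}
The lower bound applies to the pressure of any Stokes flow of finite energy, integrable or not. Indeed, if $q\in L^{p'}_{\rm loc}(\Omega)$ and $\norm{\nabla q}_*<\infty$, then there is $h$ in $W^{1,p'}_{\rm loc}(\Omega)$ with $\norm{q-h}_{p'}+\norm{\delta\nabla h}_{p'}\leq C\norm{\nabla q}_*$. To see this, apply the theorem on an increasing sequence of relatively compact open sets which exhausts $\Omega$. Their capacitary distances increase to $\delta$, since a function admissible for $F\cap\ov{B_r(x)}$ is admissible for a neighbourhood of this set. Now take a weak limit.
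\end{remark}

The proof of Theorem~\ref{th:main} occupies the following subsections. The upper bound is in Subsection~\ref{ss:hardy}. After choosing $\eps_0$ in Subsection~\ref{ss:thin}, we bound $K(q)$ by local oscillations of $q$ in Subsection~\ref{ss:medians}. The test fields which control these oscillations are built in Subsection~\ref{ss:fields} and used in Subsection~\ref{ss:end}.

\subsection{Hardy's inequality}\label{ss:hardy}

\begin{lemma}\label{lem:hardy}
If $u$ is Lipschitz with compact support in $\Omega$, then $\norm{u/\delta}_p\leq C\norm{\nabla u}_p$.
\end{lemma}

\begin{proof}
For $j$ in $\Z$, let $X_j$ be a maximal $2^{-j}$-separated subset of $\{x\in\Omega:2^{-j-1}<\delta(x)\leq2^{-j}\}$, and put $a_j(x)=\sum_{z\in X_j}\exp(-2^j|x-z|)$. Then
\[
0\leq a_j\leq C,\qquad|\nabla a_j|\leq2^ja_j,\qquad\delta^{-p}\leq C\sum_j2^{jp}a_j.
\]
We claim that, for Lipschitz $v$ with compact support in $\Omega$,
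\begin{equation}\label{eq:onescale}
2^{jp}\int|v|^pa_j\leq C\int|\nabla v|^pa_j.
\end{equation}
It is enough to treat one term of $a_j$, and to take $j=0$ and $z=0$. The field $Y(x)=-e^{-|x|}x/\max\{|x|,2n\}$ has bounded divergence, and $\Div Y\geq\frac12e^{-|x|}$ when $|x|>2n$. Integrating $|v|^p\Div Y$ by parts and using Young's inequality, we get
\[
\int|v|^pe^{-|x|}\leq C\int|\nabla v|^pe^{-|x|}+C\int_{B_{2n}(0)}|v|^p.
\]
Since $\kappa(0,2n)\geq(4n)^{-n}\eps$ by \eqref{eq:mono}, the claim follows from (C1).

Now restrict all indices to $|j|\leq J$, and set $U=\sum_j2^{jp}a_j$ and $S_j=\sum_{i>j}a_i$. For $0<\beta\leq1$ we have the pointwise bounds
\begin{equation}\label{eq:three}
\sum_ja_je^{-p\beta S_j}\leq\frac C\beta,\qquad|\nabla S_j|^p\leq CU,\qquad U\leq C\sum_j2^{jp}a_je^{-p\beta S_j}.
\end{equation}
The first holds because $a_je^{-p\beta S_j}\leq C\int_{S_j}^{S_j+a_j}e^{-p\beta t}\,dt$. For the second, use $\sum_i2^ia_i\leq Ct+t^{1-p}U$ with $t=U^{1/p}$. For the third, let $m$ be the least index with $S_m\leq1$. The terms of $U$ with $j\geq m$ are clearly controlled. If $m>-J$ then $\sum_{j\geq m}a_j>1$, and so the remaining terms sum to at most $C2^{mp}\leq C\sum_{j\geq m}2^{jp}a_j$.

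Apply \eqref{eq:onescale} to $v=ue^{-\beta S_j}$ and sum over $j$. By \eqref{eq:three},
\[
\int|u|^pU\leq\frac C\beta\int|\nabla u|^p+C\beta^{p-1}\int|u|^pU.
\]
Choose $\beta$ so small that the last term can be absorbed, and let $J\to\infty$.
\end{proof}

If $h\in\Lip$ and $u\in\Cinf_0(\Omega,\R^n)$, then $\int q\Div u=\int(q-h)\Div u-\int u\cdot\nabla h$. The lemma therefore gives $\norm{\nabla q}_*\leq CK(q)$.

\subsection{Thin cubes}\label{ss:thin}

Put $\rho=\eps^{p'-1}$. Suppose that $Q$ is a dyadic cube of side $1$ and that $k>\kappa(Q)$. We construct an exceptional set $Z$ for $Q$.

Choose a Lipschitz function $\phi$ with $0\leq\phi\leq1$, $\phi=1$ on $F\cap B_Q$ and $\int(|\nabla\phi|^p+\phi^p)\leq L^nk$, taking $\phi=0$ if $F\cap B_Q$ is empty. Set
\[
\psi=M\phi,\qquad d\nu=|\nabla\phi|^p\,dx.
\]
The function $\psi$ is Lipschitz and $\psi\geq\phi$. Since $M$ is bounded on $W^{1,p}(\R^n)$ (see \cite{Ki}), we have $\int(|\nabla\psi|^p+\psi^p)\leq c_1k$. By (C1) applied to $1-\phi$,
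\begin{equation}\label{eq:star}
\kappa(x,t)\leq c_2t^{p-n}\nu(B_t(x))\qquad\text{if }x\in\ov{3Q},\ \psi(x)\leq\tfrac12,\ 0<t\leq1.
\end{equation}
Call a ball $B_t(x)$ \emph{heavy} if $t\leq\rho$ and $c_2t^{p-n}\nu(B_t(x))\geq\eps$. Let $Z$ be the union of $\{\psi>\frac14\}$ and of the balls $B_{Lt}(x)$ for which $B_t(x)$ is heavy.

\begin{lemma}\label{lem:Z}
Every point $x$ of $3Q\setminus Z$ lies in $\Omega$ and satisfies $\delta(x)\geq\rho$. Moreover $\sum_i|\pi_iZ|\leq c_3k$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:star} and the fact that $\psi=1$ on $F\cap B_Q$. On each line in the $i$th direction which meets $\{\psi>\frac14\}$, the integral of $|\partial_i\psi|^p+\psi^p$ is bounded below in terms of $p$. This takes care of the projections of $\{\psi>\frac14\}$. By Vitali's lemma there are disjoint heavy balls $B_{t_m}(x_m)$ such that the balls $B_{3Lt_m}(x_m)$ cover the rest of $Z$, and
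\[
\sum_mt_m^{n-1}\leq\rho^{p-1}\sum_mt_m^{n-p}\leq c_2\nu(\R^n)\leq c_2L^nk.\qedhere
\]
\end{proof}

Given $x$ and $y$ in $3Q$, let $\gamma(x,y)$ be the polygonal path with vertices
\[
z_i=(y_1,\dots,y_i,x_{i+1},\dots,x_n),\qquad0\leq i\leq n.
\]
Its $i$th segment projects under $\pi_i$ to the single point $\pi_iz_i$. Hence, for any set $S$,
\begin{equation}\label{eq:paths}
\big|\{(x,y)\in3Q\times3Q:\gamma(x,y)\cap S\neq\emptyset\}\big|\leq3^{n+1}\sum_i|\pi_iS|.
\end{equation}

We can now fix the constants. By the weak type inequality for $M$, there is $\lambda$ in $(0,\frac14)$, depending only on $n$, such that for every measurable set $S$,
\begin{equation}\label{eq:lambda}
\Big|\bigcup\{P\text{ dyadic}:|S\cap3P|\geq2^{-n-2}|P|\}\Big|\leq\frac{|S|}{4\lambda}.
\end{equation}
Choose $\eta$ in $(0,1)$ with
\begin{equation}\label{eq:eta}
2\cdot3^{n+1}c_3\eta\leq\lambda^2/8,
\end{equation}
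and with $\eta\leq\Capa_1(\{0\})$ if $p>n$. Put $\eps_0=2^{-n}\eta$. From now on, $0<\eps\leq\eps_0$.

A dyadic cube $Q$ of any size is called \emph{thin} if $\kappa(Q)<\eta$, and \emph{thick} otherwise. For a thin cube we always take $k<\eta$. By \eqref{eq:mono},
\begin{equation}\label{eq:thick}
Q\text{ thick}\quad\Longrightarrow\quad\delta\leq2L\ell(Q)\ \text{ on }\Omega\cap3Q,
\end{equation}
while by Lemma~\ref{lem:Z} and scaling,
\begin{equation}\label{eq:thin}
Q\text{ thin}\quad\Longrightarrow\quad\big|\{x\in\Omega\cap Q:\delta(x)\geq\rho\ell(Q)\}\big|\geq\tfrac12|Q|.
\end{equation}

\subsection{A maximal function of medians}\label{ss:medians}

Fix $q$ in $L^{p'}(\Omega)$. For each dyadic cube $R$ choose a median $m_R$ of $q$ on $R$. Then $|m_R|\leq2|R|^{-1}\int_R|q|$, and if $q$ takes values in an interval on more than half of $R$, that interval contains $m_R$. Define $I_Q=[m_Q^-,m_Q^+]$ and $\omega(Q)=m_Q^+-m_Q^-$, where
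\begin{align*}
m_Q^+&=\inf\{t:|3Q\cap\{q>t\}|\leq\lambda|Q|\},\\
m_Q^-&=\sup\{t:|3Q\cap\{q<t\}|\leq\lambda|Q|\}.
\end{align*}
The set $E_Q=3Q\cap\{q\notin I_Q\}$ has measure at most $2\lambda|Q|$, so $m_Q\in I_Q$. Each of the sets $3Q\cap\{q\geq m_Q^+\}$ and $3Q\cap\{q\leq m_Q^-\}$ has measure at least $\lambda|Q|$.

Say that a dyadic cube $Q$ is \emph{admissible} for a point $x$ of $\Omega\cap Q$ if every dyadic cube $P$ with $x\in P\subset Q$ is thin. This is so whenever $2L\ell(Q)<\delta(x)$, by \eqref{eq:thick}. For $x$ in $\Omega$, let
\[
N(x)=\sup\big\{|q(x)-m_R|:\ Q\text{ admissible for }x,\ R\subset3Q,\ \ell(R)=\ell(Q)\big\}.
\]
Since $N\leq|q|+CMq$, we know in advance that $\norm N_{p'}$ is finite.

\begin{lemma}\label{lem:KN}
$K(q)\leq C\norm N_{p'}$.
\end{lemma}

\begin{proof}
For each $j$, take a smooth nonnegative partition of unity $(\varphi_R)$ indexed by the cubes of generation $j+1$, with $\varphi_R$ supported in the interior of $3R$ and $|\nabla\varphi_R|\leq C2^j$. Put $g_j=\sum_Rm_R\varphi_R$. Take also a Lipschitz function $\theta_j$, with $0\leq\theta_j\leq1$ and $|\nabla\theta_j|\leq C2^j$, which equals $1$ on the thick cubes $Q$ of generation $j$ and is supported in the union of the corresponding cubes $3Q$. Fix an integer $J$, and define
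\[
h_J=0,\qquad h_j=\theta_jg_j+(1-\theta_j)h_{j-1}\quad(j>J).
\]
On a compact subset of $\Omega$, $\theta_j$ vanishes for large $j$. So $h=\lim h_j$ is locally Lipschitz in $\Omega$, and with $w_j=\prod_{i>j}(1-\theta_i)$ we have
\begin{equation}\label{eq:gradh}
\nabla h=\sum_{j>J}w_j\big((g_j-h_{j-1})\nabla\theta_j+\theta_j\nabla g_j\big)\qquad\text{a.e.\ in }\Omega.
\end{equation}

Let $N'=N+\sum_R|m_R|\ind_R$, the sum being over generation $J+1$. If $w_j(x)\neq0$, then the cube of generation $j+1$ containing $x$ is admissible for $x$. Consequently, at such a point,
\[
|g_j-q|\leq N,\qquad|\nabla g_j|\leq C2^jN,\qquad|h_j-q|\leq N'.
\]
The last inequality is clear for $j=J$, and follows for $j>J$ by induction, since either $\theta_j(x)=1$ or $w_{j-1}(x)\neq0$. In particular $|h-q|\leq N'$.

At almost every point where $w_j\nabla\theta_j\neq0$ we have $\theta_j<1$, and hence $w_{j-1}\neq0$. Thus the $j$th term of \eqref{eq:gradh} is bounded by $C2^jN'$. By \eqref{eq:thick}, it vanishes unless $2^j\leq2L/\delta$. Summing, we get $\delta|\nabla h|\leq CN'$, so that $K(q)\leq C\norm{N'}_{p'}$. Finally, $\norm{N'-N}_{p'}\to0$ as $J\to-\infty$, by dominated convergence.
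\end{proof}

\begin{lemma}\label{lem:sparse}
There is a constant $\Lambda$, depending only on $n$, $p$ and $\eps$, such that
\[
\norm N_{p'}^{p'}\leq C\sup_{\mathcal S}\sum_{Q\in\mathcal S}\omega(Q)^{p'}|Q|,
\]
where $\mathcal S$ ranges over the $\Lambda$-Carleson families of thin cubes.
\end{lemma}

\begin{proof}
By monotone convergence, we may discard all cubes of generation less than some fixed $J$ from the definition of $N$. Call a thin cube a \emph{top} if it has generation $J$, or has a later generation and a thick parent. In the second case, $\rho\ell(Q)\leq\delta\leq4L\ell(Q)$ on at least half of $Q$, by \eqref{eq:thick} and \eqref{eq:thin}. These subsets have bounded overlap, so the tops form a $C$-Carleson family.

The \emph{successors} of a dyadic cube $Q$ are the maximal dyadic cubes $P\subset Q$ with $|E_Q\cap3P|\geq2^{-n-2}|P|$. By \eqref{eq:lambda} they cover at most half of $Q$. If a dyadic cube $P\subset Q$ lies in no successor, then $m_R\in I_Q$ for each dyadic $R\subset3P$ with $\ell(R)\geq\ell(P)/2$. Applying this to the parent of a successor $P$ shows that $m_P\in I_P\cap I_Q$. Also $q(x)\in I_Q$ for almost every $x$ in $Q$ which lies in no successor.

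For a top $Q$, consider $Q$, its successors, their successors, and so on. Keep those cubes $P$ for which all the dyadic cubes from $P$ to $Q$ are thin, and let $\mathcal S$ be the family obtained from all the tops. Given a dyadic cube $P^*$, at most one top strictly containing $P^*$ contributes subcubes of $P^*$, and their total measure is at most $2|P^*|$. Each top $Q\subset P^*$ contributes at most $2|Q|$. So $\mathcal S$ is $C$-Carleson.

For $x$ in $\Omega$, the largest admissible cube is a top $P_0$. For almost every $x$, the chain $P_0\supset P_1\supset\cdots$ of iterated successors containing $x$ is finite, and its members belong to $\mathcal S$. The union of the intervals $I_{P_i}$ is connected, and it contains $q(x)$ and every median which occurs in $N(x)$. Hence $N\leq\sum_{Q\in\mathcal S}\omega(Q)\ind_Q$, and \eqref{eq:carleson} finishes the proof.
\end{proof}

\subsection{Vector fields in a thin cube}\label{ss:fields}

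In this subsection $Q$ is a thin cube of side $1$, $\kappa(Q)<k<\eta$, and $\psi$, $\nu$ and $Z$ are as in Subsection~\ref{ss:thin}. Let $\rho'$ be the power of $2$ with $2L\rho'<\rho\leq4L\rho'$. Let $r\leq\rho'$ be another power of $2$, to be chosen at the very end. \emph{The constants $C$ do not depend on $r$.}

Let $\widehat Z$ be the union of the dyadic cubes $R\subset3Q$ for which
\[
r\leq\ell(R)\leq1\qquad\text{and}\qquad|R\cap Z|>\tfrac12|R|.
\]
For each of these, $\pi_iZ$ covers more than half of the dyadic cube $\pi_iR$, and therefore $|\pi_i\widehat Z|\leq2|\pi_iZ|$. By Lemma~\ref{lem:Z}, \eqref{eq:paths} and \eqref{eq:eta},
\begin{equation}\label{eq:blocked}
\big|\{(x,y)\in3Q\times3Q:\gamma(x,y)\cap\widehat Z\neq\emptyset\}\big|\leq\lambda^2/8.
\end{equation}
By a \emph{cell} we mean a dyadic cube of side $r$ contained in $3Q\setminus\widehat Z$. By \eqref{eq:blocked} and Fubini's theorem, the union of the closures of the cells has a connected component $D$ with
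\begin{equation}\label{eq:D}
|3Q\setminus D|\leq\lambda/4.
\end{equation}

The first lemma transports mass through $D$, ignoring the part of $F$ that lies there. The point is that the bounds for $a$ and for its diagonal derivatives are independent of $r$.

\begin{lemma}\label{lem:transport}
Let $\Pi$ be a measurable set of pairs $(x,y)$ for which $\gamma(x,y)$ lies in the cells of $D$. Define $f$ by
\[
\int fg=\iint_\Pi\big(g(x)-g(y)\big)\,dx\,dy\qquad\forall g\in L^1(\R^n).
\]
Then there is a field $a$ in $W^{1,4p}(\R^n,\R^n)$, vanishing outside $D$, such that $\Div a=f$ and
\[
\norm a_\infty+\sum_i\norm{\partial_ia_i}_{4p}+r\norm{\nabla a}_{4p}\leq C.
\]
\end{lemma}

\begin{proof}
Fix a smooth function with integral $1$ supported in the open unit cube. For $z$ in a cell, let $b_z$ be its translate and dilate with integral $1$ supported in that cell. With $z_i=z_i(x,y)$ as before, put
\[
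f_i=\iint_\Pi b_{z_i}\,dx\,dy,\qquad0\leq i\leq n.
\]
The pairs for which $z_i$ lies in a given cell have measure $3^nr^n$, so $|f_i|\leq C$ and $|\nabla f_i|\leq C/r$. For $1\leq i\leq n$, let $a_i'$ be the integral of $f_{i-1}-f_i$ from $-\infty$ in the $i$th variable. The functions $b_{z_{i-1}}$ and $b_{z_i}$ differ by a translation in this variable, so the integral of their difference is supported in the cells met by the $i$th segment of $\gamma(x,y)$. Thus $a'$ is supported in $D$, satisfies the stated bounds, and has divergence $f_0-f_n$.

The function $f-(f_0-f_n)$ is bounded by $C$, vanishes outside $D$, and has mean zero on each cell. Apply Bogovski\u{\i}'s operator \cite{Bo} on each cell, with exponent $4np$. This gives a field $a''$, vanishing on the boundaries of the cells and outside $D$, with $\Div a''=f-(f_0-f_n)$ and $\norm{\nabla a''}_{4p}\leq C$. By Morrey's inequality on each cell, $|a''|\leq Cr$. Take $a=a'+a''$.
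\end{proof}

The second lemma supplies the elongated cut-offs.

\begin{lemma}\label{lem:cutoff}
There are a subset $V$ of $D\cap\Omega$ and functions $\chi_1,\dots,\chi_n$ in $W^{1,p}_{\rm loc}(\R^n)$, with values in $[0,1]$, such that
\begin{enumerate}
\item[(i)] $\delta(x)\geq\rho$ and $\int_0^r\kappa(x,t)^{p'-1}\,\frac{dt}t\leq1$ whenever $x\in V$;
\item[(ii)] each $\chi_i$ vanishes almost everywhere in a neighbourhood of $D\setminus V$; and
\item[(iii)] $\norm{\nabla\chi_i}_p^p\leq Ck/r$ and $\norm{\partial_i\chi_i}_p^p+|\{\chi_i<1\}|\leq Ckr^{p-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $p>n$ then $F\cap B_Q$ is empty, and we take $V=D$ and $\chi_i=1$. Suppose that $p\leq n$. Put $c_4=\frac12(2^nc_2)^{1-p'}$ and
\[
V=\{x\in D:\psi(x)<\tfrac12,\ W^\nu_r(x)\leq c_4\rho\}.
\]
Let $x\in V$. Then $x\in\Omega$, and \eqref{eq:star} gives the bound on the integral in (i). Suppose that $B_t(x)$ were heavy. If $t\leq r/2$, then integration from $t$ to $2t$ would give $W^\nu_r(x)\geq(2^{-n}\eps/c_2)^{p'-1}\log2>c_4\rho$. If $t>r/2$, then $B_{Lt}(x)$, and hence $Z$, would contain a cell. Both are impossible, so $\delta(x)\geq\rho$ by \eqref{eq:star}. This proves (i).

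Next we show that
\begin{equation}\label{eq:capDV}
\Capa_r(D\setminus V)\leq Ck.
\end{equation}
The set where $W_r^\nu>c_4\rho$ is handled by (C3). For the rest, note that $(\psi-\frac14)_+$ vanishes on at least half of each cell $R$, so that by Poincar\'e's inequality
\[
r^{-p}\int_{3R}(\psi-\tfrac14)_+^p\leq C\int_{3R}|\nabla\psi|^p.
\]
Choose $\zeta$ equal to $1$ near $D$ and supported in the union of these cubes $3R$, with $0\leq\zeta\leq1$ and $|\nabla\zeta|\leq C/r$. Then $8\zeta(\psi-\frac14)_+$ is admissible for $D\cap\{\psi\geq\frac12\}$, and \eqref{eq:capDV} follows.

Let $T_i$ be the linear map which multiplies the $i$th coordinate by $r$ and fixes the others. By \eqref{eq:capDV} and (C2), there is a function $g$ with $g\geq1$ almost everywhere near $T_i(D\setminus V)$ and $\int(|\nabla g|^p+r^{-p}|g|^p)\leq Ck$. Set
\[
\chi_i=\min\{1,(2-2g\circ T_i)_+\}.
\]
Then (ii) holds. Since $\det T_i=r$ and $\partial_i(g\circ T_i)=r(\partial_ig)\circ T_i$, we have
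\[
\norm{\nabla\chi_i}_p^p\leq\frac{2^p}r\norm{\nabla g}_p^p,\quad
\norm{\partial_i\chi_i}_p^p\leq2^pr^{p-1}\norm{\nabla g}_p^p,\quad
|\{\chi_i<1\}|\leq\frac{2^p}r\norm g_p^p.
\]
This proves (iii).
\end{proof}

\subsection{Proof of the lower bound}\label{ss:end}

By the Hahn--Banach theorem, there is a matrix field $G$ in $L^{p'}(\Omega)$ with $\norm G_{p'}=\norm{\nabla q}_*$ and
\begin{equation}\label{eq:G}
\int q\Div u=\int G:\nabla u
\end{equation}
for every $u$ in $W^{1,p}$ with compact support in $\Omega$. Put $\sigma=(2p)'$, so that $1<\sigma<p'$, and define
\begin{gather*}
H=r^{-1}|G|+r^{1/(4p')}MN,\\
V_Q=\Big\{x\in3Q:\int_0^{r\ell(Q)}\kappa(x,t)^{p'-1}\,\frac{dt}t\leq1\Big\}.
\end{gather*}

\begin{proposition}\label{prop:osc}
If $r$ is sufficiently small in terms of $n$, $p$ and $\eps$, then every thin cube $Q$ satisfies
\[
\omega(Q)\leq C\Big(\frac1{|Q|}\int_{3Q}H^\sigma\Big)^{1/\sigma}+C\Big(\frac{\kappa(Q)^{p'-1}}{|Q|}\int_{V_Q}H^{p'}\Big)^{1/p'}.
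\]
\end{proposition}

\begin{proof}
The statement is invariant under dyadic dilations, so assume that $\ell(Q)=1$ and use the notation of Subsection~\ref{ss:fields}. Let $Y$ be the subset of $V$ on which every $\chi_i$ equals $1$. By \eqref{eq:D} and Lemma~\ref{lem:cutoff}, $|3Q\setminus Y|\leq\lambda/2$ when $r$ is small. Let $\Pi$ consist of the pairs of points of $3Q\cap Y$ for which
\[
q(x)\geq m_Q^+,\qquad q(y)\leq m_Q^-,\qquad\gamma(x,y)\cap\widehat Z=\emptyset.
\]
By \eqref{eq:blocked}, $|\Pi|\geq\lambda^2/8$. With $f$ and $a$ as in Lemma~\ref{lem:transport}, it follows that
\begin{equation}\label{eq:fq}
\tfrac18\lambda^2\omega(Q)\leq\int fq.
\end{equation}

Define $u=(\chi_1a_1,\dots,\chi_na_n)$. This field belongs to $W^{1,p}$ and is supported in a compact subset of $V$. Its divergence is $f+e$, where
\[
e=\sum_i(\chi_i-1)\partial_ia_i+\sum_ia_i\partial_i\chi_i=:e_1+e_2.
\]
Both $\Div u$ and $f$ vanish outside $V$ and have integral zero, so the same is true of $e$. By Lemmas~\ref{lem:transport} and~\ref{lem:cutoff} and H\"older's inequality,
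\[
\norm{e_1}_{2p}\leq Cr^{1/(4p')},\qquad\norm{e_2}_p\leq Ck^{1/p}r^{1/p'}.
\]
Also $|\nabla u|\leq|\nabla a|+C\sum_i|\nabla\chi_i|$. So, by \eqref{eq:G}, for any constant $c$ we have
\begin{equation}\label{eq:test}
\begin{split}
\int fq&=\int_VG:\nabla u-\int_Ve\,(q-c)\\
&\leq Cr^{-1}\big(\norm G_{L^\sigma(V)}+k^{1/p}\norm G_{L^{p'}(V)}\big)\\
&\qquad+Cr^{1/(4p')}\big(\norm{q-c}_{L^\sigma(V)}+k^{1/p}\norm{q-c}_{L^{p'}(V)}\big).
\end{split}
\end{equation}

It remains to choose $c$. Let $\mathcal R$ be the family of dyadic cubes of side $\rho'$ which contain a cell of $D$. If $R\in\mathcal R$, then $|R\setminus Z|\geq\frac12|R|$ by the definition of $\widehat Z$, and $R$ is admissible for each $y$ in $R\setminus Z$ because $\delta(y)\geq\rho>2L\rho'$. Hence $|m_R-m_{R'}|\leq2N(y)$ for every $R'$ in $\mathcal R$ which touches $R$. Averaging over $y$ gives $|m_R-m_{R'}|\leq C\int_{3Q}N$. Now $D$ is connected and $\mathcal R$ has at most $(3/\rho')^n$ members. So there is a constant $c$ with $|m_R-c|\leq C\int_{3Q}N$ for all $R$ in $\mathcal R$. By Lemma~\ref{lem:cutoff}~(i), each $R$ in $\mathcal R$ is also admissible for the points of $R\cap V$. Therefore
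\[
|q-c|\leq N+C\int_{3Q}N\leq C\,MN\qquad\text{a.e.\ on }V.
\]
Insert this in \eqref{eq:test} and use \eqref{eq:fq}. Since $V\subset V_Q$ up to a null set, we obtain
\[
\omega(Q)\leq C\norm H_{L^\sigma(3Q)}+Ck^{1/p}\norm H_{L^{p'}(V_Q)}.
\]
Now let $k$ decrease to $\kappa(Q)$.
\end{proof}

To sum these estimates we need the bound
\begin{equation}\label{eq:overlap}
\sum_{Q\text{ dyadic}}\kappa(Q)^{p'-1}\ind_{V_Q}\leq C\log(1/r).
\end{equation}
Fix $x$, consider finitely many cubes $Q$ with $x\in V_Q$, and let $\ell$ be the largest of their sides. There are at most $3^n$ in each generation, and $\kappa(Q)\leq4^n\kappa(x,t)$ when $2L\ell(Q)\leq t\leq4L\ell(Q)$. As $\kappa$ is bounded, their contribution is at most
\[
C\int_0^{4L\ell}\kappa(x,t)^{p'-1}\,\frac{dt}t\leq C\Big(1+\int_{r\ell}^{4L\ell}\frac{dt}t\Big),
\]
which proves \eqref{eq:overlap}.

Let $\mathcal S$ be a $\Lambda$-Carleson family of thin cubes. The first term in Proposition~\ref{prop:osc} is at most $C\inf_Q(M(H^\sigma))^{1/\sigma}$, and can be summed using \eqref{eq:carleson} and the maximal theorem, because $\sigma<p'$. The second is summed using \eqref{eq:overlap}. Thus $\sum_{Q\in\mathcal S}\omega(Q)^{p'}|Q|\leq C\log(1/r)\norm H_{p'}^{p'}$, and Lemma~\ref{lem:sparse} yields
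\[
\norm N_{p'}^{p'}\leq C\log(1/r)\big(r^{-p'}\norm G_{p'}^{p'}+r^{1/4}\norm N_{p'}^{p'}\big).
\]
Choose $r$, depending only on $n$, $p$ and $\eps$, so small that the last term can be absorbed. Then $K(q)\leq C\norm N_{p'}\leq C\norm{\nabla q}_*$ by Lemma~\ref{lem:KN}. Theorem~\ref{th:main} is proved.\hfill$\square$

\section{The isoperimetric characterisation}\label{s:iso}

Suppose now that $|\Omega|<\infty$. By \eqref{eq:thin} all large cubes are thick, so $\delta$ is bounded. Let $\cdiv$, $\cP$ and $\ciso$ be the best constants, possibly infinite, in the following three statements.
\begin{enumerate}
\item[(a)] Each $f$ in $L^p(\Omega)$ with mean zero has a solution of \eqref{eq:div} with $\norm{\nabla u}_p\leq\cdiv\norm f_p$.
\item[(b)] Each $h$ in $\Lip$ satisfies $\inf_{c\in\R}\norm{h-c}_{L^{p'}(\Omega)}\leq\cP\norm{\delta\nabla h}_{p'}$.
\item[(c)] Each open set $E\subset\Omega$ with $|E|\leq\frac12|\Omega|$ satisfies \eqref{eq:iso} with $c=\ciso$.
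\end{enumerate}
By the open mapping theorem, \eqref{eq:div} is solvable precisely when $\cdiv<\infty$.

\begin{theorem}\label{th:iso}
Suppose that $|\Omega|<\infty$ and $0<\eps\leq\eps_0$. Then
\begin{gather*}
C^{-1}(1+\cP)\leq\cdiv\leq C(1+\cP),\\
C^{-1}\ciso^{1/p'}\leq\cdiv\leq C(1+\ciso).
\end{gather*}
In particular, the three constants are all finite or all infinite, and which of these cases occurs does not depend on $\eps$.
\end{theorem}

The second line is of the type of the inequalities of J.~Cheeger \cite{Ch} and P.~Buser \cite{Bu}.

\begin{proof}
By duality, $\cdiv$ is the best constant in
\begin{equation}\label{eq:necas}
\inf_{c\in\R}\norm{q-c}_{L^{p'}(\Omega)}\leq\cdiv\norm{\nabla q}_*\qquad\forall q\in L^{p'}(\Omega).
\end{equation}
Taking $q$ in $\Lip$ and using Theorem~\ref{th:main} gives $\cP\leq C\cdiv$, and clearly $\cdiv\geq n^{-1/2}$. On the other hand, the left-hand side of \eqref{eq:necas} is at most $(1+\cP)K(q)$, so $\cdiv\leq C(1+\cP)$.

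Next, let $h$ in $\Lip$ have median zero on $\Omega$. Apply (c) to the level sets of $h_+^{p'}$. The coarea formula gives
\[
\int h_+^{p'}\leq\ciso\int\delta\,|\nabla(h_+^{p'})|\leq p'\ciso\norm{h_+}_{p'}^{p'-1}\norm{\delta\nabla h_+}_{p'}.
\]
The same holds for $h_-$, and so $\cP\leq p'\ciso$.

It remains to bound $\ciso$. Let $E$ be as in (c) and take $q=\ind_E$, so that each $\omega(Q)$ is $0$ or $1$. Suppose that $Q$ is thin, $\ell(Q)=1$ and $\omega(Q)=1$. Then $3Q\cap E$ and $3Q\setminus E$ both have measure at least $\lambda$. By Lemma~\ref{lem:Z}, \eqref{eq:paths} and \eqref{eq:eta}, the pairs in their product for which $\gamma(x,y)$ avoids $Z$ have measure at least $\lambda^2/2$. Each of these paths meets $\Sigma=(3Q\cap\partial E)\setminus Z$. By \eqref{eq:paths} again, $\sum_i|\pi_i\Sigma|\geq3^{-n-1}\lambda^2/2$, whence $\Haus^{n-1}(\Sigma)\geq C^{-1}$. Moreover $\Sigma\subset\Omega$ and $\delta\geq\rho$ on $\Sigma$. After scaling, we conclude that every thin cube satisfies
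\[
\omega(Q)^{p'}|Q|\leq C\ell(Q)\,\Haus^{n-1}\big(\{x\in3Q\cap\Omega\cap\partial E:\rho\ell(Q)\leq\delta(x)\}\big).
\]
Sum over $Q$. By Lemmas~\ref{lem:KN} and~\ref{lem:sparse},
\[
K(\ind_E)^{p'}\leq C\int_{\Omega\cap\partial E}\delta\,d\Haus^{n-1}.
\]
Since $\norm{\ind_E-c}_{L^{p'}(\Omega)}\geq\frac12|E|^{1/p'}$ for every $c$, it follows from \eqref{eq:necas} and Theorem~\ref{th:main} that $\ciso\leq C\cdiv^{p'}$.
\end{proof}

\begin{remark}
Take $p=2$ and $\eps=\eps_0$. Then $\beta=1/\cdiv$ is the inf-sup constant of $\Omega$, and $\mu=1/\cP^2$ is the spectral gap of the operator $-\Div(\delta^2\nabla)$ with Neumann conditions. The theorem says that $\beta^2$ and $\min\{1,\mu\}$ are comparable, with constants depending only on $n$. Costabel and M.~Dauge \cite{CD} proved that a bounded planar domain has $\beta>0$ if and only if it supports the Friedrichs inequality for conjugate harmonic functions. So \eqref{eq:iso} characterises those domains as well.
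\end{remark}

\section{Dependence on the exponent and on the domain}\label{s:consequences}

\begin{corollary}\label{cor:exponent}
Suppose that $|\Omega|<\infty$ and that \eqref{eq:div} is solvable on $\Omega$ for the exponent $p$. Then it is solvable for every exponent in $(1,p]$. For each $p_0$ in $(1,n]$, there is a bounded domain on which it is solvable exactly when $1<p\leq p_0$.
\end{corollary}

There is no such threshold above $n$, since $\delta$ is then the Euclidean distance, in agreement with \cite{JKK}.

\begin{proof}
Let $1<s<p$, and indicate the exponent in $\kappa$ by a subscript. Multiplying admissible functions by a cut-off and using H\"older's inequality, we see that $\kappa_s^{1/s}$ is bounded by a constant multiple of $\kappa_p^{1/p}$. Hence, given $\eps$, we have $\delta_{p,\eps'}\leq\delta_{s,\eps}$ for all small $\eps'$. Thus \eqref{eq:iso} for $p$ implies \eqref{eq:iso} for $s$.

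For the example, take a compact subset $S$ of $B_1(0)$ with $0<\Haus^{n-p_0}(S)<\infty$. Let $F_0$ be the union of $\{0\}$ and the sets
\[
z+4^{-m}S,\qquad z\in4^{-m}\Z^n\cap B_{2^{-m}}(0),\quad m\geq2,
\]
and let $\Omega=B_1(0)\setminus F_0$. We use the standard comparison of capacity with Hausdorff measure \cite[Section 5.1]{AH}. If $p\leq p_0$ then $F_0$ has zero capacity, so $W_0^{1,p}(\Omega)=W_0^{1,p}(B_1(0))$ and \eqref{eq:div} is solvable. If $p>p_0$ then $S$ has positive capacity. For small $\eps$ and large $m$, it follows that $\delta\leq2n4^{-m}$ on $\Omega\cap\ov{B_{2^{-m-1}}(0)}$. The sets $E=\Omega\cap B_{2^{-m-1}}(0)$ then show that $\ciso=\infty$.
\end{proof}

The same example shows that, when $p\leq n$, one cannot replace $\delta$ by the Euclidean distance in Theorem~\ref{th:intro}.

\begin{corollary}\label{cor:bilip}
Let $\Phi:\Omega\to\Omega'$ be a homeomorphism between open subsets of $\R^n$ such that $\Phi$ and $\Phi^{-1}$ are locally Lipschitz with constant $A$. Then
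\[
\norm{\nabla(q\circ\Phi)}_{*,\Omega}\leq c\norm{\nabla q}_{*,\Omega'}\qquad\forall q\in L^{p'}(\Omega'),
\]
where $c$ depends only on $n$, $p$ and $A$. If the sets have finite measure, then \eqref{eq:div} is solvable on $\Omega$ if and only if it is solvable on $\Omega'$.
\end{corollary}

\begin{proof}
Let $\delta'$ be the capacitary distance of $\Omega'$, with $\eps=\eps_0$. Take $h$ in the space $\Lip$ of $\Omega'$, and $u$ in $\Cinf_0(\Omega,\R^n)$. Integrating by parts and changing variables, we get
\[
\int_\Omega(q\circ\Phi)\Div u\leq c\norm{q-h}_{p'}\norm{\nabla u}_p+c\int_{\Omega'}|u\circ\Phi^{-1}|\,|\nabla h|.
\]
By Lemma~\ref{lem:hardy} in $\Omega'$, the last integral is at most $c\norm{\nabla u}_p\norm{\delta'\nabla h}_{p'}$. Take the infimum over $h$ and apply Theorem~\ref{th:main} in $\Omega'$. The final assertion follows from \eqref{eq:necas}.
\end{proof}

The potential maps of \cite{CM,CMT} act on forms of every degree, whereas our results concern only the top degree. The last remark explains this restriction.

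\begin{remark}
The analogue of \eqref{eq:upgrade} for the curl is false when $n=3$ and $p=2$. Write $x=(x',x_3)$ and let $\Omega=\{|x'|>t^2\}$, where $t$ is small. If $|x'|\geq t$ then $\kappa(x,r)\leq C/\log(1/t)$ for all $r$, and so $\delta(x)=\infty$. Choose smooth functions $\phi_t$, supported in the unit disc and equal to $1$ for $|x'|\leq t$, which tend to $0$ in $W^{1,2}(\R^2)$ as $t\to0$. Fix $\zeta$ in $\Cinf_0(\R^2)$ equal to $1$ on the unit disc, and a nonzero function $b$ in $\Cinf_0(\R)$. Put
\[
v=\big(0,0,\phi_t(x')b'(x_3)\big),\qquad j=v-\nabla\big(\zeta(x')b(x_3)\big).
\]
Then $j\in\Cinf_0(\Omega,\R^3)$, $j/\delta=0$, and $\norm{\rot j}_2\leq C\norm{\nabla v}_2\to0$.

Suppose that $u\in\dot W^{1,2}_0(\Omega,\R^3)$ and $\rot u=\rot j$. Then $w=v-u$ is curl free on $\R^3$, so $|\widehat w_3|\leq|\xi_3||\widehat w|/|\xi|$. Since $\int_{\R^2}\xi_3^2|\xi|^{-4}\,d\xi'=\pi$, the Cauchy--Schwarz inequality bounds the $L^2$ norm of $w_3$ on each vertical line by $C\norm{\nabla w}_2$. But $w_3=b'$ on $F$. Hence $\norm{\nabla u}_2$ stays away from zero as $t\to0$.
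\end{remark}

\begin{thebibliography}{99}

\bibitem{AD} G.~Acosta and R.~G.~Dur\'an, \emph{Divergence Operator and Related Inequalities}, SpringerBriefs in Mathematics, Springer, New York, 2017.

\bibitem{ADM} G.~Acosta, R.~G.~Dur\'an and M.~A.~Muschietti, Solutions of the divergence operator on John domains, \emph{Adv. Math.} \textbf{206} (2006), 373--401.

\bibitem{AH} D.~R.~Adams and L.~I.~Hedberg, \emph{Function Spaces and Potential Theory}, Springer, Berlin, 1996.

\bibitem{Bo} M.~E.~Bogovski\u{\i}, Solution of the first boundary value problem for an equation of continuity of an incompressible medium, \emph{Dokl. Akad. Nauk SSSR} \textbf{248} (1979), 1037--1040.

\bibitem{Bu} P.~Buser, A note on the isoperimetric constant, \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) \textbf{15} (1982), 213--230.

\bibitem{Ch} J.~Cheeger, A lower bound for the smallest eigenvalue of the Laplacian, in \emph{Problems in Analysis}, Princeton Univ. Press, 1970, 195--199.

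\bibitem{CD} M.~Costabel and M.~Dauge, On the inequalities of Babu\v{s}ka--Aziz, Friedrichs and Horgan--Payne, \emph{Arch. Ration. Mech. Anal.} \textbf{217} (2015), 873--898.

\bibitem{CM} M.~Costabel and A.~McIntosh, On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains, \emph{Math. Z.} \textbf{265} (2010), 297--320.

\bibitem{CMT} M.~Costabel, A.~McIntosh and R.~J.~Taggart, Potential maps, Hardy spaces, and tent spaces on special Lipschitz domains, \emph{Publ. Mat.} \textbf{57} (2013), 295--331.

\bibitem{DRS} L.~Diening, M.~R\r{u}\v{z}i\v{c}ka and K.~Schumacher, A decomposition technique for John domains, \emph{Ann. Acad. Sci. Fenn. Math.} \textbf{35} (2010), 87--114.

\bibitem{Du} R.~G.~Dur\'an, An elementary proof of the continuity from $L^2_0(\Omega)$ to $H^1_0(\Omega)^n$ of Bogovskii's right inverse of the divergence, \emph{Rev. Un. Mat. Argentina} \textbf{53} (2012), 59--78.

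\bibitem{DMRT} R.~G.~Dur\'an, M.~A.~Muschietti, E.~Russ and P.~Tchamitchian, Divergence operator and Poincar\'e inequalities on arbitrary bounded domains, \emph{Complex Var. Elliptic Equ.} \textbf{55} (2010), 795--816.

\bibitem{HW} L.~I.~Hedberg and T.~H.~Wolff, Thin sets in nonlinear potential theory, \emph{Ann. Inst. Fourier (Grenoble)} \textbf{33} (1983), 161--187.

\bibitem{JKK} R.~Jiang, A.~Kauranen and P.~Koskela, Solvability of the divergence equation implies John via Poincar\'e inequality, \emph{Nonlinear Anal.} \textbf{101} (2014), 80--88.

\bibitem{Ki} J.~Kinnunen, The Hardy--Littlewood maximal function of a Sobolev function, \emph{Israel J. Math.} \textbf{100} (1997), 117--124.

\bibitem{Le} A.~K.~Lerner, A pointwise estimate for the local sharp maximal function with applications to singular integrals, \emph{Bull. Lond. Math. Soc.} \textbf{42} (2010), 843--856.

\bibitem{Ma} V.~Maz'ya, \emph{Sobolev Spaces with Applications to Elliptic Partial Differential Equations}, second edition, Springer, Heidelberg, 2011.

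\bibitem{Ma18} V.~Maz'ya, Seventy five (thousand) unsolved problems in analysis and partial differential equations, \emph{Integral Equations Operator Theory} \textbf{90} (2018), Paper No.~25.

\bibitem{MS} V.~Maz'ya and M.~Shubin, Can one see the fundamental frequency of a drum?, \emph{Lett. Math. Phys.} \textbf{74} (2005), 135--151.

\bibitem{Ne} J.~Ne\v{c}as, \emph{Les m\'ethodes directes en th\'eorie des \'equations elliptiques}, Masson, Paris, 1967.

\bibitem{Wa} A.~Wannebo, Hardy inequalities, \emph{Proc. Amer. Math. Soc.} \textbf{109} (1990), 85--95.

\end{thebibliography}

\end{document}
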